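\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Res}{Res}

\title{On multiplier rigidity with cycles of bounded period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
McMullen proved that a rational map which is not a flexible Latt\`es map is determined, up to finitely many conjugacy classes, by the multipliers of its cycles. We show that the cycles of period at most $14$ suffice, in every degree.

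We follow a family with constant multipliers to infinity in moduli space, where it is described by a piecewise linear map on a tree together with rational maps between spheres. If the tree branches early, we find a short cycle whose multiplier blows up. If it branches late, we find a short cycle whose multiplier is not constant. As an application, we bound the number of conjugacy classes of degree $d$ with given multipliers by $d^{O(d)}$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The {\em multiplier} of a fixed point $z$ of an iterate $f^n$ of a rational map is the number $(f^n)'(z)$. It does not change under conjugation. The elementary symmetric functions of the multipliers of the $d^n+1$ fixed points of $f^n$ therefore define a morphism $\sigma_n$ on the moduli space $\M_d=\Rat_d/\PSL_2(\C)$ of maps of degree $d\geq 2$ (see \cite[\S 4.5]{Sil07}).

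The multipliers are constant along the families of flexible Latt\`es maps. These form a closed curve $\LL_d\subseteq \M_d$ when $d$ is a square, and $\LL_d$ is empty otherwise \cite{Mil06}. McMullen showed that there are no other such families.

\begin{theorem}[{\cite[Corollary 2.3]{McM87}}]\label{thm:McM}
A subset of $\M_d-\LL_d$ on which all the maps $\sigma_n$, $n\geq1$, are constant is finite.
\end{theorem}

By the Noetherian property, there is an integer $N(d)$ such that $(\sigma_1,\dots,\sigma_{N(d)})$ already has finite fibers on $\M_d-\LL_d$. This argument gives no estimate for $N(d)$, and it leaves open whether $N(d)$ must grow with $d$. Our purpose is to settle this question.

The tool is the description of a degenerating family by its action on the Berkovich line, which resembles a {\em tree mapping scheme} in Luo's work \cite{Luo20}. Such a scheme consists of a piecewise linear map on a tree, whose slopes are local degrees, and of rescaling limits acting between spheres placed at the vertices. The Berkovich action has both parts, and we use both. The tree map locates the short cycles, and the rescaling limit at one well-chosen vertex controls their multipliers.

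\subsection*{Multipliers of short cycles}
Our main result is the following.

\begin{theorem}\label{thm:main}
For every $d\geq 2$, the map $(\sigma_1,\dots,\sigma_{14})$ has finite fibers on $\M_d-\LL_d$.
\end{theorem}

\begin{remark}
The fixed points alone do not suffice when $d\geq3$. Their $d+1$ multipliers satisfy one relation, while $\dim \M_d=2d-2$. So the best constant lies between $2$ and $14$. We do not determine it.
\end{remark}

Theorem \ref{thm:main} comes from a local statement at infinity in moduli space. Let $\K=\C((t^{\R}))$ be the field of Hahn series, with $|t|=e^{-1}$. It contains the germs of meromorphic functions at $t=0$, so a meromorphic family of rational maps is a single rational map over $\K$. A cycle in $\PP^1(\K)$ is {\em repelling} if its multiplier $\lambda$ satisfies $|\lambda|>1$. For a meromorphic family, this means that the multiplier blows up as $t\to0$.

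\begin{theorem}\label{thm:local}
Let $f$ be a rational map of degree at least $2$ over $\K$. If every cycle of period at most $14$ has its multiplier in $\C$, then $f$ has no repelling cycle in $\PP^1(\K)$.
\end{theorem}

\begin{remark}
It is not enough to assume that the multipliers of the short cycles are bounded. Already in degree $5$, the first repelling cycle can have arbitrarily large period (see \S\ref{sec:eg}).
\end{remark}

\subsection*{Discussion on related work}
For quadratic maps, Milnor showed that $\sigma_1$ is an embedding \cite{Mil93}. For polynomials of any degree, Huguin showed that periods $1$ and $2$ give a finite morphism \cite{Hug24}. Cubic maps are studied in \cite{HT13, Got23, Fav25}. For rational maps of arbitrary degree, Gorbovickis proved that the multipliers of $2d-2$ cycles are algebraically independent under mild conditions on the periods \cite{Gor15}. Ji and Xie proved that the full multiplier spectrum is generically injective \cite{JX23b}. These last two results concern the generic fiber. We know of no earlier explicit value of $N(d)$ for any $d\geq4$.

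Trees with piecewise linear dynamics were introduced by Shishikura \cite{Shi89}. In \cite{Luo20} they are combined with rescaling limits to model hyperbolic maps with disconnected Julia sets. Our families need not be hyperbolic, so we follow Kiwi \cite{Kiw15} and find the tree and the rescaling limits in the Berkovich line.

The approach to Theorem \ref{thm:McM} through non-archimedean dynamics at the punctures of a curve is due to Ji and Xie \cite{JX23a}. When {\em all} multipliers are bounded, the work of Luo \cite{Luo22} and of Favre and Rivera-Letelier \cite{FRL25} shows that the tree reduces to an interval, as it does for McMullen's Cantor set of circles \cite{McM88}. See also Favre's study of the blow-up of multipliers \cite{Fav25}. Producing repelling cycles from simple islands is a classical use of Ahlfors' theory. Non-archimedean versions appear in \cite{Ben08, Hug24}, and \S\ref{sec:early} adapts this idea.

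The new difficulty is that finitely many periods only make the tree look like an interval for a bounded time. A branch can hide near an end. We show in \S\ref{sec:late} that such a branch is still felt by a cycle of period at most $7$. Theorem \ref{thm:McM} is used once, at the very end, and we do not give a new proof of it.

\subsection*{Application: counting maps with the same multipliers}
Since the period in Theorem \ref{thm:main} is explicit, so is the number of choices in McMullen's theorem.

\begin{cor}\label{cor:count}
Every fiber of $(\sigma_1,\dots,\sigma_{14})$ contains at most $d^{29(2d+1)}$ points of $\M_d-\LL_d$.
\end{cor}

\subsection*{Structure of the paper}
In \S\ref{sec:tms} we recall the tree of spheres attached to a map over $\K$ and define its branching time. Examples follow in \S\ref{sec:eg}. Early branching is treated in \S\ref{sec:early} and late branching in \S\ref{sec:late}. Theorems \ref{thm:main} and \ref{thm:local} and Corollary \ref{cor:count} are proved in \S\ref{sec:rigid}.

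\section{Trees of spheres}\label{sec:tms}
Throughout, $f$ is a rational map of degree $d\geq2$ over $\K$. The field $\K$ is algebraically closed and spherically complete, with value group $\R$ and residue field $\C$. The words {\em cycle}, {\em fixed point} and {\em critical point} refer to points of $\PP^1(\K)$, unless we speak of an interval map.

\subsection*{The tree map and the rescaling limits}
Let $\bP$ be the Berkovich projective line over $\K$. It is a compact tree whose ends are the points of $\PP^1(\K)$. All its other points are of type II, and we call them {\em vertices}.

A {\em disc} at a vertex $x$ is a component of $\bP-\{x\}$. The discs at $x$ are the points of a Riemann sphere $\hat\C_x$. The map $f$ acts on $\bP$, and at each vertex it induces a non-constant complex rational map
$$
R_x:\hat\C_x\longrightarrow\hat\C_{f(x)},
$$
its reduction, or rescaling limit, at $x$. For a disc $D$ at $x$ we write $f_*D=R_x(D)$. The {\em multiplicity} of $D$ is the local degree of $R_x$ at $D$.

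We use the following standard facts, for $f$ and its iterates (see \cite{BR10, Ben19, Fab13}).
\begin{enumerate}[label=(T\arabic*)]
\item The map $f$ is continuous and open on $\bP$. Each point has $d$ preimages counted with local degree, and $\deg_xf=\deg R_x$ at a vertex. Along a short initial segment of an arc entering a disc $D$, the slope and the local degree of $f$ equal the multiplicity of $D$. Every arc that leaves $f(x)$ through $f_*D$ lifts to an arc that leaves $x$ through $D$.

\item Let $D$ be a disc at $x$. If $D$ contains no preimage of $f(x)$, then $f$ maps $D$ onto $f_*D$, with degree equal to the multiplicity of $D$. Otherwise $f(D)=\bP$.

\item Let $U$ be a component of the preimage of a disc $B$. Then $f:U\to B$ is proper, of some degree $e$. If $U$ has $b$ boundary points, then $1\leq b\leq e$, and $U$ contains $e+b-2$ critical points, counted with multiplicity. This is the Riemann--Hurwitz formula in residue characteristic $0$. If $e=1$, then $U$ is a disc, mapped isomorphically onto $B$, and we call it a {\em simple island} over $B$.

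\item The Julia set $J\subseteq\bP$ is non-empty, compact and completely invariant. It contains the repelling cycles and misses every disc $D$ with $f(D)\subseteq D$. The forward images of an open set meeting $J$ cover $J$. If some vertex is completely invariant, then $f$ has potential good reduction and no repelling cycle.

\item If $f$ maps a disc $D$ isomorphically onto a disc $D'\supsetneq D$, then $D$ contains a repelling fixed point.
\end{enumerate}

\subsection*{The axis and its laps}
The {\em axis} is the open arc of $\bP$ from $0$ to $\infty$. We identify it with $\R$, so that $\xi\in\R$ is the vertex of the circle $\log|z|=\xi$. The two {\em axis discs} at $\xi$ are the disc $D^-_\xi$ containing $0$ and the disc $D^+_\xi$ containing $\infty$. All other discs at $\xi$ are {\em side discs}. We use the reduction $w$ of $t^\xi z$ as the coordinate on $\hat\C_\xi$, so that the axis discs are $w=0$ and $w=\infty$.

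A rational map $g$ is {\em monomial} at $\xi$ if $g(\xi)$ lies on the axis and $g$ maps every side disc at $\xi$ onto a side disc. In that case $g$ has no zero or pole with $\log|z|=\xi$, and its reduction at $\xi$ has the form $aw^\kappa$ with $\kappa\neq0$. A {\em lap} of $g$ is an open interval on which $g$ is monomial at every point. On a lap $\kappa$ is constant, and $g$ is affine with slope $\kappa$.

\subsection*{The time of a disc}
\begin{defn}
The {\em time} $\tau(D)\in\{0,1,\dots,\infty\}$ of a disc $D$ is the least $n$ with $J\subseteq f^n(D)$. The {\em branching time} of $f$ is the least $n$ for which there are three pairwise disjoint discs of time at most $n$.
\end{defn}

If $\tau(D)\leq n$, then $J\subseteq f^n(D)$ and $D$ meets $J$. A larger disc has a smaller or equal time. Three pairwise disjoint discs lie in three different discs at a single vertex, so in the definition of the branching time we may take the three discs at one vertex.

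\begin{lem}\label{lem:time}
Let $D$ be a disc and $j\geq1$.
\begin{enumerate}
\item We have $\tau(D)\leq\tau(f^j_*D)+j$. If $\tau(D)>j$, then $f^j(D)=f^j_*D$ and equality holds.
\item If $x\in\bP$ and a component $B$ of $\bP-\{x\}$ satisfies $J\subseteq f^n(B)$, then $B$ contains the closure of a disc of time at most $n$.
\item If $f$ has a repelling cycle, then its branching time is finite.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from (T2). For (2), exhaust $B$ by an increasing sequence of discs with closure in $B$. Their images under $f^n$ form an increasing open cover of the compact set $J$.

For (3), let $z$ be a repelling point of period $p$. Every small disc $D$ around $z$ satisfies $D\subseteq f^p(D)$. By (T4) and compactness, $D$ has finite time. The point $z$ is not exceptional, so it has three distinct iterated preimages. Small disjoint discs around them have finite time.
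\end{proof}

\section{Examples}\label{sec:eg}
The examples of this section are not used in the proofs. They show what has to be ruled out. We write $v(z)=-\log|z|$.

\subsection*{Trees that do not branch}
Consider McMullen's family $f(z)=z^2+t/z^3$ \cite{McM88}. Its tree map is $v\mapsto\min(2v,1-3v)$. The intervals $[0,\frac16]$ and $[\frac29,\frac13]$ are both mapped onto $[0,\frac13]$, and $J$ is the resulting Cantor set (compare \cite[\S 3]{Luo20}). The branching time is infinite. The family leaves every compact subset of $\M_5$, but all its multipliers stay bounded. A degenerating flexible Latt\`es family behaves in the same way, except that $J$ is a whole interval \cite{FRL25}.

\subsection*{A branch hidden near an end}
Let $0<\epsilon<\frac1{100}$ be rational, put $\gamma=\frac13-\epsilon$, and split the triple pole:
$$
f(z)=z^2+\frac{t}{z^2(z-t^\gamma)}.
$$
The side disc $D=\{v(z-t^\gamma)>\gamma\}$ is mapped isomorphically onto the axis disc $\{v<3\epsilon\}$. The five zeros of $f$ lie on the circle $v=\frac15$. Points of this circle are attracted to $\infty$. At every other point $z\neq0,\infty$ outside $D$, the side disc containing $z$ contains no zero or pole, so $|zf'(z)/f(z)|\leq1$. Hence a cycle that avoids $D$ is not repelling.

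The valuation doubles as long as it is less than $\frac15$. So a cycle that visits $D$ has period at least $\log_2\frac1{15\epsilon}$. On the other hand, repeated pullback of $D$ along the lap of slope $2$ gives a simple island inside $f(D)$, and (T5) then gives a repelling cycle.

Thus the multipliers can be bounded up to any prescribed period without all being bounded. Note that the vertex of $D$ is followed by a long run of monomial steps. This is the feature that we exploit in \S\ref{sec:late}.

\section{From early branching to a repelling cycle}\label{sec:early}
We begin with a version of the islands theorem.

\begin{lem}\label{lem:islands}
Let $g$ be an iterate of $f$, and let $D$ be a disc with $J\subseteq g(D)$. Among any eight pairwise disjoint discs that meet $J$, there is one over which $g$ has a simple island contained in $D$.
\end{lem}
\begin{proof}
Let $x$ be the boundary point of $D$. At most one of the eight discs contains $g(x)$. Each of the others is contained in $g_*D$ or is disjoint from it, and one of these alternatives holds for at least four.

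In the first case put $D_0=D$ and $B=g_*D$. In the second case, shrink $D$ slightly to a disc $D_0$ with $J\subseteq g(D_0)$ and $g(\partial D_0)\in g_*D$. This is possible by Lemma \ref{lem:time}(2) and (T1). Let $B$ be the disc at $g(\partial D_0)$ that contains $g(x)$. In both cases $B$ is a disc at $g(\partial D_0)$ containing four of the given discs.

Since $B$ meets $J$, some component $U$ of $g^{-1}(B)$ meets $D_0$. It does not contain $\partial D_0$, so $U\subseteq D_0$. Let $e$ be the degree of $g$ on $U$. By (T3), $U$ contains at most $2e-2$ critical points. A component of degree $e'\geq2$ of the preimage of a disc contains at least $e'-1\geq e'/2$ critical points. If $U$ contained no simple island over any of the four discs, it would therefore contain at least $4\cdot e/2=2e$ critical points.
\end{proof}

\begin{prop}\label{prop:early}
If the branching time $n$ is finite, then $f$ has a repelling cycle of period at most $n+7$. If moreover $d\geq4$, it has one of period at most $n+4$.
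\end{prop}
\begin{proof}
Put $(i,j)=(1,3)$ if $d\geq4$, and $(i,j)=(2,5)$ otherwise. Then $d^i\geq4$ and $d^j\geq20$.

Let $b$ be a vertex with three discs of time at most $n$, and let $Y=f^{-i}(b)$. At $y\in Y$, mark the discs that $f^i_*$ sends to one of these three. They have time at most $n+i$. If $e_y=\deg_yf^i$, then by the Riemann--Hurwitz formula on $\hat\C_y$ there are at least $3e_y-(2e_y-2)=e_y+2$ marked discs at $y$.

Take the convex hull of $Y$, and attach a short leg in each marked disc that is disjoint from $Y$. This finite tree has valence at least $e_y+2$ at each $y$, so it has at least $2+\sum e_y=2+d^i\geq6$ leaves. The leaves are the ends of the legs, and the corresponding marked discs are pairwise disjoint. We obtain six pairwise disjoint discs $D_1,\dots,D_6$ of time at most $n+i$.

Let $s_k$ be the number of simple islands of $f^j$ over $D_k$. Counting the critical points of $f^j$ as in Lemma \ref{lem:islands} gives
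$$
\sum_{k=1}^6\frac{d^j-s_k}{2}\leq 2d^j-2,\qquad\text{so}\qquad\sum_{k=1}^6 s_k\geq2d^j+4\geq44 .
$$
Hence $s_k\geq8$ for some $k$. These simple islands are pairwise disjoint and meet $J$. By Lemma \ref{lem:islands}, $f^{n+i}$ has a simple island $D'\subseteq D_k$ over one of them. We have $D'\neq D_k$, because $f^{n+i}(D_k)$ contains $J$ and a single island does not. So $f^{n+i+j}$ maps $D'$ isomorphically onto $D_k\supsetneq D'$, and (T5) applies.
\end{proof}

\section{From late branching to a non-constant multiplier}\label{sec:late}
In this section we assume that $f$ has a repelling cycle but no repelling fixed point, and we write $n$ for its branching time. Our goal is the following.

\begin{prop}\label{prop:late}
If $n\geq7$, then $d\geq4$. If $n\geq11$, then $f$ has a cycle of period at most $7$ whose multiplier is not in $\C$.
\end{prop}

We assume $n\geq7$ from now on.

\subsection{The core interval}
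\begin{lem}\label{lem:two}
There are two disjoint discs of time at most $2$.
\end{lem}
\begin{proof}
Suppose not. The closures of the discs of time at most $2$ are then pairwise intersecting closed subtrees of $\bP$, so they have a common point $x$. By Lemma \ref{lem:time}(2), no component $B$ of $\bP-\{x\}$ satisfies $J\subseteq f^2(B)$. Put $x'=f(x)$ and $x''=f^2(x)$. By (T2), $x$ is the only preimage of $x''$ under $f^2$. Each component of $\bP-\{x''\}$ is the image of a component of $\bP-\{x\}$, so
\begin{equation}\label{eq:notone}
J\text{ is not contained in a single component of }\bP-\{x''\}.
\end{equation}

No vertex is completely invariant, by (T4). A completely invariant point of $\PP^1(\K)$ is superattracting, and so is not in $J$. In view of \eqref{eq:notone}, this shows $x'\neq x$.

Both $x$ and $x'$ have local degree $d$, and so does every point $p$ between them. Indeed, each disc at $p$ lies in a component of $\bP-\{x\}$ or of $\bP-\{x'\}$, so it is not mapped onto $\bP$. Thus $f$ maps $[x,x']$ homeomorphically onto $[x',x'']$.

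Let $r$ be the retraction of $\bP$ onto $[x,x']$, and let $p\in[x,x']$ satisfy $r(f(p))=p$. Then $p\neq x$. Also $f(p)\neq p$, since $f(x')\neq x'$ and no vertex is completely invariant. So $f(p)$ lies in a disc $B$ at $p$ that is disjoint from $[x,x']$.

The disc at $p$ containing $x$ has multiplicity $d$. It is sent to the disc at $f(p)$ containing $x'$, which also contains $p$. Hence $f(B)$ is one of the other discs at $f(p)$, and $f(B)\subseteq B$. So $B$ misses $J$. But $x''\in B$, because $f(p)\in[x',x'']$. This contradicts \eqref{eq:notone}.
\end{proof}

For $2\leq k\leq n-1$, let $E_k$ be the set of vertices at which two discs have time at most $k$, and put $E=E_{n-1}$. These sets increase with $k$ and are non-empty by Lemma \ref{lem:two}.

A disc that contains a point of $E_k$ contains one of its two distinguished discs. It follows that $E_k$ is connected and, by the definition of $n$, has no branch point. By Lemma \ref{lem:time}(2), $E_k$ continues from each of its points into both distinguished discs. So $E_k$ is an open arc. After a conjugation, we may assume that $E$ lies on the axis. At each $x\in E$, the distinguished discs are then the axis discs, and
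\begin{equation}\label{eq:side}
\text{every side disc at a point of $E$ has time at least $n$.}
\end{equation}

Define the {\em level} of $x\in E$ by $\ell(x)=\max(\tau(D^-_x),\tau(D^+_x))$, so that $E_k=\{\ell\leq k\}$. Fix a point $c\in E_2$. If $\ell(x)\geq3$, we call the axis disc at $x$ containing $c$ the {\em inner} disc, and the other one the {\em outer} disc. The inner disc has time at most $2$, and the outer disc has time $\ell(x)$.

\begin{lem}\label{lem:core}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item A disc of time at most $j$ contains a point of $f^{-j}(c)$.
\item A disc $D$ with $3\leq\tau(D)\leq n-1$ is the outer disc at a point of $E$.
\item If $x\in E$ and $\ell(x)\geq4$, then $f(x)\in E$ and $\ell(f(x))=\ell(x)-1$. Moreover, $f$ maps the outer disc at $x$ onto the outer disc at $f(x)$.
\item If $f^j(x)\in E_k$ and $j+k\leq n-1$, then $x\in E_{j+k}$ and $f^j$ is monomial at $x$.
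\end{enumerate}
\end{lem}
\begin{proof}
(a) Both axis discs at $c$ meet $J$. So a connected set containing $J$ contains $c$.

(b) The disc $D$ does not contain $c$, and by \eqref{eq:side} it is not a disc at $c$. At the vertex $\partial D$, the disc containing $c$ is therefore a second disc of time at most $n-1$.

(c) Apply Lemma \ref{lem:time}(1) and (b) to the outer disc at $x$.

(d) At least two discs at $x$ are sent by $f^j_*$ to axis discs, and all such discs have time at most $j+k$. So $x\in E_{j+k}$, and these are exactly the two axis discs at $x$. Each side disc $D$ at $x$ has time greater than $j$. Hence $f^j(D)=f^j_*D$, which is a side disc.
\end{proof}

\subsection{The slopes of the tree map}
By Lemma \ref{lem:core}(d), $f^{-1}(E_{n-2})$ is a disjoint union of laps $\Lambda_1<\dots<\Lambda_m$ of $f$, contained in $E$. Each is mapped onto $E_{n-2}$ with some slope $\pm d_i$, and $\sum d_i=d$. The set $f^{-2}(c)$ lies in $E_4$ and has $m^2$ points. By Lemma \ref{lem:core}(a) it has points on both sides of $c$. Thus $m\geq2$.

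\begin{lem}\label{lem:slope}
We have $d_i\geq2$ for every $i$. In particular $d\geq4$.
\end{lem}
\begin{proof}
Let $I\subseteq E_4$ be the convex hull of $f^{-2}(c)$. It contains $c$. Since $n\geq7$, the set $f^{-2}(I)$ consists of $m^2$ disjoint closed intervals $I_{ij}\subseteq\Lambda_i$ with $f(I_{ij})\subseteq\Lambda_j$. Each contains one point of $f^{-2}(c)$. So all of them, except the first and the last, lie in the interior of $I$.

Suppose $d_i=1$. Then $I_{ii}$ is as long as $I$, so it is the first or the last of these intervals. By symmetry, assume it is the last. Then $i=m$. Also $f$ is increasing on $\Lambda_m$, since otherwise the last interval would be $I_{m1}$.

Let $c'$ be the preimage of $c$ in $\Lambda_m$. The disc $D^+_{c'}$ contains no preimage of $c$, so $f$ maps it isomorphically onto $D^+_c$. If $c'\leq c$, then $f(D^+_c)\subseteq D^+_c$, which is impossible because $D^+_c$ meets $J$. If $c'>c$, then (T5) gives a repelling fixed point, contrary to our assumption.
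\end{proof}

\subsection{Multipliers on a fixed circle}
The next lemma is the only place where we need multipliers to be constant, and not just bounded.

\begin{lem}\label{lem:circle}
Let $g$ be a rational map over $\K$, all of whose fixed points have their multipliers in $\C$. Let $\Lambda$ be a bounded lap of $g$, with endpoints $\alpha,\beta$ and slope $\kappa$, where $|\kappa|\geq2$. Suppose that
\begin{enumerate}
\item the affine map $g|_\Lambda$ fixes a point $x\in\Lambda$ with $|x-\beta|\leq|x-\alpha|$; and
\item exactly $\nu\geq1$ side discs at $\beta$ are sent by $g_*$ to axis discs.
\end{enumerate}
Then $|\kappa-1|\leq2\nu$.
\end{lem}
\begin{proof}
After conjugating by $1/z$ if necessary, assume $\alpha<\beta$. Put
$$
\eta(z)=\frac{zg'(z)}{\kappa\, g(z)}-1 .
$$
This function has no pole on the annulus $\log|z|\in\Lambda$. Let $\varphi(\xi)$ be the logarithm of its Gauss norm at the vertex $\xi$. At each point of $\Lambda$ the reduction of $g$ is $aw^\kappa$, so $\varphi<0$ on $\Lambda$.

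Let $R$ be the reduction of $g$ at $\beta$. The reduction of $\eta$ at $\beta$ is $wR'/(\kappa R)-1$. It is finite at $0$ and $\infty$. It has a simple pole at each of the $\nu$ zeros and poles of $R$ in $\C^*$, and no other pole. So it is a rational function of degree $\nu\geq1$. Hence $\eta\not\equiv0$ and $\varphi(\beta)=0$. The left slope of $\varphi$ at $\beta$ is the order of this reduction at $w=0$, which is at most $\nu$.

The function $\varphi$ is convex and piecewise affine on $[\alpha,\beta]$. Its slope jumps at $\xi$ by the number of zeros of $\eta$ with $\log|z|=\xi$. In particular all its slopes are at most $\nu$, and
\begin{equation}\label{eq:lower}
\varphi(x)\geq-\nu(\beta-x).
\end{equation}

At $x$, the equation $aw^\kappa=w$ has $|\kappa-1|$ simple roots in $\C^*$. By Hensel's lemma they lift to fixed points $z$ of $g$ with $\log|z|=x$. The multiplier of such a point is $\kappa(1+\eta(z))$, where $|\eta(z)|<1$. As this multiplier lies in $\C$, we get $\eta(z)=0$. So the slope of $\varphi$ jumps by at least $|\kappa-1|$ at $x$, and its left slope there is at most $\nu-|\kappa-1|$. By convexity, \eqref{eq:lower} and (1),
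$$
0\geq\varphi(\alpha)\geq\varphi(x)+(|\kappa-1|-\nu)(x-\alpha)\geq(|\kappa-1|-2\nu)(x-\alpha).\qedhere
$$
\end{proof}

\subsection{A short cycle near the first branch}
We now construct a lap that violates the conclusion of Lemma \ref{lem:circle}. Its orbit passes next to the first branch of the tree and then makes three monomial steps. These steps multiply $|\kappa|$ by at least $8$ and do not change $\nu$.

\begin{proof}[Proof of Proposition \ref{prop:late}]
The first assertion is Lemma \ref{lem:slope}. Assume $n\geq11$.

\smallskip
{\bf Step 1: a side disc of time at most $n+2$.}
We show that there is such a disc at some point of $E$. Let $b$ be a vertex with three discs of time at most $n$. If $b=c$, or if $b$ lies in a side disc at $c$, then a side disc at $c$ has time at most $n$. So assume that $b$ lies in an axis disc at $c$.

The $m^2\geq4$ points of $f^{-2}(c)$ lie in $E_4$, and $f^2$ is monomial at each of them. Two consecutive ones bound an annulus, which is a component of $\bP-f^{-2}(c)$. These annuli are mapped by $f^2$ alternately onto $D^-_c$ and $D^+_c$. So one of them contains a preimage $b'$ of $b$. Three discs at $b'$ have time at most $n+2$. If $b'$ lies on the axis, then $b'\in E$ and one of the three is a side disc. Otherwise $b'$ lies in a side disc at a point of $E$, and this side disc contains two of the three.

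\smallskip
{\bf Step 2: the first side disc.}
Let $\mu$ be the least time of a side disc at a point of $E$. By \eqref{eq:side} and Step 1, $n\leq\mu\leq n+2$. Put
$$
j=\mu-n+1\in\{1,2,3\},\qquad G=f^j .
$$
The side discs of time $\mu$ at points of $E$ are pairwise disjoint, and each contains a point of $f^{-\mu}(c)$. So there are finitely many. The image of each under $G$ is a disc of time $n-1$, hence an outer disc. Choose one of them, $D$, for which $G(D)$ is maximal under inclusion. Let $y\in E$ be its boundary point, and put
$$
a_0=G(y),\qquad a_i=f^i(a_0).
$$
By Lemma \ref{lem:core}(c), $\ell(a_i)=n-1-i$ for $0\leq i\leq4$.

We have $y\in E_3$. Otherwise $f$ would be monomial at $y$ by Lemma \ref{lem:core}(c),(d), and $f(D)$ would be a side disc of time $\mu-1$ at a point of $E$.

The discs at $y$ that $G_*$ sends to the inner disc at $a_0$ have time at most $j+2<n$. So they are axis discs, and there are at most two. Choose one of them with the largest multiplicity $k_1$. Then $\deg_yG\leq2k_1$. Let $\nu_0$ be the number of side discs at $y$ that $G_*$ sends to an axis disc. They are all sent to the outer disc at $a_0$, and $D$ is one of them. Hence
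\begin{equation}\label{eq:nu0}
1\leq\nu_0\leq2k_1 .
\end{equation}

Lift the arc from $a_0$ to $c$ under $G$, starting at $y$ in the chosen axis disc, and call the lift $C$. Its other endpoint lies in $G^{-1}(c)\subseteq E_5$, so $C\subseteq E_5$.

The interior of $C$ is a lap of $G$, necessarily of slope $\pm k_1$. Indeed, otherwise $G$ would map a side disc $D'$ at an interior point $y'$ of $C$ onto an axis disc at $G(y')$. The point $G(y')$ lies strictly between $c$ and $a_0$, so $\tau(D')\leq j+n-1=\mu$. Thus $\tau(D')=\mu$, and $G(D')$ is the outer disc at $G(y')$. It strictly contains $G(D)$, contrary to the choice of $D$.

\smallskip
{\bf Step 3: closing up.}
By symmetry, assume $a_3>c$. Since $a_4\in E_{n-2}$, the point $a_3$ lies in one of the laps $\Lambda_i$ of $f$. Let $C'\subseteq E_6$ be the preimage of $C$ in this lap.

The compact set $C\cup C'\cup\{c,a_4\}$ consists of points of level less than $\ell(a_3)=n-4$, because $n\geq11$. So it lies to the left of $a_3$, inside the open arc $E_{n-4}$. Choose $\alpha_0\in E_{n-4}$ to the left of this set, and put $\Gamma=(\alpha_0,a_3)$. Then
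\begin{equation}\label{eq:inside}
C\cup C'\cup\{a_4\}\subseteq\Gamma .
\end{equation}

By Lemma \ref{lem:core}(d), $f^3$ is monomial at every preimage of a point of $E_{n-4}$. It sends the outer disc at $a_0$ to the outer disc at $a_3$. So $\Gamma$ lifts to a lap $\Gamma_0$ of $f^3$ that ends at $a_0$ and lies on its inner side. Its slope is $\pm k_2$ with $k_2\geq8$, by Lemma \ref{lem:slope}.

We claim that $\Gamma_0$ lies between $c$ and $a_0$. Otherwise $\Gamma_0$ contains the whole open interval between these points. The axis disc at $c$ containing $a_0$ is the union of this interval, the point $a_0$, the side discs at all these points, and the outer disc at $a_0$. So $f^3$ maps it into $D^+_{\alpha_0}$. This is impossible, because the first disc has time at most $2$ and the second does not contain $J$.

We can therefore pull $\Gamma_0$ back by $G$ to a subinterval of $C$ ending at $y$, and then by $f$ to a subinterval $\Lambda$ of $C'$. It is a lap of
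$$
g=f^3\circ G\circ f=f^{j+4},
$$
mapped onto $\Gamma$ with a slope $\kappa$ satisfying $|\kappa|=d_ik_1k_2$. One endpoint $\beta$ of $\Lambda$ satisfies $f(\beta)=y$ and $g(\beta)=a_3$.

By \eqref{eq:inside}, $\Gamma$ contains the closure of $\Lambda$, so $g|_\Lambda$ fixes a point $x$. Both $x$ and $a_3$ lie in $\Lambda_i$, and both $f(x)\in C$ and $a_4$ lie in $\Gamma$. Hence
$$
|a_3-x|=\frac{|a_4-f(x)|}{d_i}\leq\frac{|\Gamma|}{2},
$$
where $|\Gamma|$ is the length of $\Gamma$. So $g(x)=x$ lies in the half of $\Gamma$ adjacent to $g(\beta)$. As $g$ is affine on $\Lambda$, the point $x$ lies in the half of $\Lambda$ adjacent to $\beta$.

\smallskip
{\bf Step 4: counting side discs.}
The map $f$ is monomial of degree $d_i$ at $\beta$, and $f^3$ is monomial at $a_0$. So exactly $\nu=d_i\nu_0$ side discs at $\beta$ are sent by $g_*$ to axis discs. By \eqref{eq:nu0}, $\nu\geq1$ and
$$
|\kappa-1|\geq8d_ik_1-1>4d_ik_1\geq2\nu .
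$$
By Lemma \ref{lem:circle}, some fixed point of $g=f^{j+4}$ has a multiplier outside $\C$. This multiplier is a power of the multiplier of a cycle of $f$ of period at most $j+4\leq7$.
\end{proof}

\section{Multiplier rigidity}\label{sec:rigid}
We first combine the two preceding sections.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Elements of $\C$ have absolute value at most $1$, so $f$ has no repelling cycle of period at most $14$. Suppose that it has a repelling cycle of some larger period. By Lemma \ref{lem:time}(3), its branching time $n$ is finite.

If $n\leq6$, Proposition \ref{prop:early} gives a repelling cycle of period at most $13$. If $7\leq n\leq10$, then $d\geq4$ by Proposition \ref{prop:late}, and Proposition \ref{prop:early} gives a repelling cycle of period at most $14$. If $n\geq11$, Proposition \ref{prop:late} gives a cycle of period at most $7$ whose multiplier is not in $\C$. Each case contradicts the hypothesis.
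\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that some fiber meets $\M_d-\LL_d$ in an infinite set. This set is locally closed, so it contains an irreducible algebraic curve. Choose an irreducible curve in $\Rat_d$ that dominates it, and let $X$ be a smooth projective model of the latter. We obtain a rational map $f$ of degree $d$ over the function field $\C(X)$.

Let $p\in X$. A local coordinate $t$ at $p$ gives an embedding $\C(X)\subseteq\C((t))\subseteq\K$. For $n\leq14$, the multipliers of the fixed points of $f^n$ are roots of a monic polynomial with constant coefficients, so they lie in $\C$. By Theorem \ref{thm:local}, every multiplier of $f$ over $\K$ has absolute value at most $1$. Hence, for every $n$, the coordinates of $\sigma_n(f)$ are regular at $p$.

This holds at every point of the projective curve $X$, so $\sigma_n(f)$ is constant for every $n$. We have found infinitely many points of $\M_d-\LL_d$ with the same multipliers at all periods, which contradicts Theorem \ref{thm:McM}.
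\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Let $U\subseteq\Rat_d\subseteq\PP^{2d+1}$ be the Zariski open set of maps for which $\infty$ is not periodic with period at most $14$. It meets every conjugacy class.

For $f\in U$ and $n\leq14$, write $f^n=A/B$ and $\delta=d^n$. The fixed points of $f^n$ are the roots of $A-zB$, and their multipliers are the values of $(A'-zB')/B$. So
$$
\Res_z\bigl(A-zB,\;TB-A'+zB'\bigr),
$$
taken with formal degrees $\delta+1$ and $\delta$, is a non-zero multiple of the monic polynomial in $T$ whose roots are these multipliers. Its coefficients are forms of degree $2\delta+1$ in the coefficients of $A$ and $B$. Those in turn are forms of degree $(\delta-1)/(d-1)$ in the coefficients of $f$.

A fiber of $(\sigma_1,\dots,\sigma_{14})$ is therefore cut out in $U$ by forms of degree less than $2d^{28}\leq d^{29}$. By B\'ezout's inequality \cite{Hei83}, it has at most $d^{29(2d+1)}$ irreducible components. By Theorem \ref{thm:main}, and because $\LL_d$ is closed, each point of $\M_d-\LL_d$ is isolated in its fiber. Distinct such points thus give distinct irreducible components in $U$.
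\end{proof}

\end{document}
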